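\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\define}[1]{\textbf{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Fixed points of surface homeomorphisms, uniformly in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pseudo-Anosov map of a closed surface with stretch factor $\lambda$ and large translation distance $d$ in the curve graph has $\lambda^{1+O(1/d)}$ fixed points, with universal constants. Wright asked whether a homeomorphism without fixed points can have $d\ge3$. We show that it cannot have $d\ge5$, and that $d=4$ occurs at most finitely often in all genera combined. In the other direction, we construct maps without fixed points, in unbounded genus $g$, for which every curve crosses its image at least $\varepsilon g$ times.
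\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$, and let $f\colon S\to S$ be an orientation-preserving homeomorphism. Its \define{translation distance} is
\[
d(f)=\min_\alpha d(\alpha,f(\alpha)),
\]
where $\alpha$ ranges over essential simple closed curves and distance is measured in the curve graph. Thus $d(f)\ge2$ says that $f$ is strongly irreducible, and $d(f)\ge3$ says that every curve fills $S$ together with its image. We show that translation distance forces fixed points in a way that does not depend on the surface.

We state the counting theorem first. We then turn to a question of Wright, and to Heegaard Floer homology.

\subsection*{Main results}
Call a constant \define{universal} if it depends on neither $S$ nor $f$.

\begin{theorem}\label{th:count}
There is a universal constant $C$ such that every pseudo-Anosov $f\colon S\to S$ with stretch factor $\lambda$ and $d(f)\ge C$ satisfies
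\[
\lambda^{1-C/d(f)}\ \le\ \#\Fix(f)\ \le\ \lambda^{1+C/d(f)}.
\]
\end{theorem}

The content is the lower bound. It passes to every homeomorphism isotopic to $f$, since a pseudo-Anosov map has the fewest fixed points in its isotopy class \cite{Thurston,BK}.

The closest earlier result, and the starting point of this paper, is due to Aougab, Futer, and Taylor \cite[Theorem 1.1]{AFT}. For strongly irreducible $f$, they prove that $\log\#\Fix(f)$ and $\log\lambda$ agree up to additive and multiplicative errors. Those errors depend on $S$ and are not explicit. Theorem~\ref{th:count} asks more of $f$, and does not treat punctured surfaces. In return, the dependence on $S$ disappears, and the ratio of the two logarithms tends to $1$. Strong irreducibility alone cannot give a bound that is uniform in $S$; see Theorem~\ref{th:examples}.

\subsection*{Homeomorphisms without fixed points}
One motivation for \cite{AFT} was the following question, which arose in the search for purely pseudo-Anosov surface subgroups of mapping class groups.

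\begin{question}[Wright; see \cite{KL} and {\cite[Question 1.5]{AFT}}]\label{q:wright}
Can a homeomorphism $f$ of a closed hyperbolic surface have no fixed points and satisfy $d(f)\ge3$?
\end{question}

By \cite{AFT}, or by earlier work of Bowditch discussed there, each genus admits only finitely many examples. This leaves open the possibility of maps without fixed points whose translation distance grows with the genus. We rule that out, and come within one of the threshold in Wright's question.

\begin{theorem}\label{th:threshold}
If $f\colon S\to S$ has no fixed points, then $d(f)\le4$. Moreover, $d(f)\le3$ apart from at most finitely many conjugacy classes of mapping classes, counted over all genera together.
\end{theorem}

We do not settle Question~\ref{q:wright}: the case $d(f)=3$ remains open. Our last theorem indicates why it is delicate. Two curves that fill must meet at least $2g-1$ times. Proposition~\ref{prop:small} below shows that a pseudo-Anosov with $d(f)\ge3$ has $\lambda\ge g^2/(C\log^4g)$, and one expects about $\lambda$ fixed points. Nevertheless, a map without fixed points can meet the second of these conditions, and the first up to a constant factor.

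\begin{theorem}\label{th:examples}
There is an $\varepsilon>0$ with the following property. In infinitely many genera $g$, there is a pseudo-Anosov $f$ with no fixed points, with $\lambda\ge g^2/5$, and with
\[
i(\alpha,f(\alpha))\ge\varepsilon g\qquad\text{for every essential simple closed curve }\alpha.
\]
\end{theorem}

\subsection*{Floer homology of mapping tori}
Let $M_f$ be the mapping torus of a pseudo-Anosov $f$, and let $r(f)$ be the rank of $\wh{HF}(M_f)$. When $g\ge3$, Liu \cite{Liu} proved that $\#\Fix(f)\le2r(f)$. Kojima and McShane \cite{KM} proved that $\operatorname{Vol}(M_f)\le3\pi|\chi(S)|\log\lambda$. These inequalities were combined with a fixed point count in \cite{AFT}, with constants depending on the genus. We obtain a uniform version.

\begin{corollary}
There is a universal $C$ such that every pseudo-Anosov in genus $g\ge3$ satisfies $d(f)\le C+C\log r(f)/\log g$. If $d(f)>C$, then
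\[
\operatorname{Vol}(M_f)\le\frac{3\pi|\chi(S)|}{1-C/d(f)}\,\log(2r(f)).
\]
\end{corollary}

\begin{proof}
When $d(f)>C$, Theorem~\ref{th:count} and Liu's inequality give $(1-C/d(f))\log\lambda\le\log(2r(f))$. Insert this into the Kojima--McShane inequality, and into \eqref{eq:lip} below, enlarging $C$ as needed.
\end{proof}

\subsection*{Proof strategy and organization}
As in the fundamental lemma of \cite{AFT}, fixed points come from flat rectangles that are crossed by their images. The link between rectangles and the curve graph is different. In place of veering triangulations and distance formulas, we use the curves formed by first returns of one foliation to a segment of the other. These are bicorns in the sense of Przytycki and Sisto \cite{PS}. When such curves are chosen at random, their expected intersection numbers are controlled by areas, and the genus does not enter.

Section~\ref{sec:background} contains background, and Section~\ref{sec:return} introduces return curves. Theorem~\ref{th:count} is proved in Section~\ref{sec:count}. Section~\ref{sec:large} finds a rectangle of definite area, which is used in Section~\ref{sec:threshold} to prove Theorem~\ref{th:threshold}. The examples are built in Section~\ref{sec:examples}.

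\section{Background}\label{sec:background}

A \define{curve} is an essential simple closed curve. The letter $C$ denotes a universal constant, whose value may change from line to line. Standard facts about pseudo-Anosov maps can be found in \cite{FM}.

\subsection{Intersection number and distance}
Curves $\alpha,\beta$ that fill $S$ have $i(\alpha,\beta)\ge2g-1$, and $i(\alpha,\beta)\ge4$ when $g=2$; see \cite{AH}. Curves that do not fill are at distance at most $2$.

We use a theorem of Bollob\'as and Szemer\'edi \cite{BS} in the following form:
\begin{equation}\label{eq:girth}
\begin{gathered}
\text{a graph with $m$ edges and first Betti number $r\ge2$}\\
\text{has an embedded cycle of length at most $Cm\log r/r$.}
\end{gathered}
\end{equation}
Part (3) of the next lemma is due to Aougab \cite{Aougab} and Bowditch \cite{Bowditch}. We follow Aougab's method to get the explicit parts as well.

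\begin{lemma}\label{lem:intersection}
Let $\alpha,\beta$ be curves and $i=i(\alpha,\beta)$.
\begin{enumerate}
\item If $i\le6g-5$, then $d(\alpha,\beta)\le3$.
\item If $i\le14g-13$, then $d(\alpha,\beta)\le4$.
\item In general, $d(\alpha,\beta)\le C+C\log(1+i)/\log g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume the curves fill and are in minimal position. The graph dual to the $i$ arcs of $\beta\smallsetminus\alpha$ is a spine of $S\smallsetminus\alpha$, so its first Betti number is at least $2g-1$. An embedded cycle of length $k$ is a curve $\gamma$ disjoint from $\alpha$ with $i(\gamma,\beta)\le k$. Deleting an edge if necessary, we have a graph with Betti number $r=2g-1$ and $m\le i$ edges.

A graph with Betti number $3$ is planar and has four faces, so some cycle uses at most half of its edges. Deleting $r-3$ edges first, we find $\gamma$ with
\begin{equation}\label{eq:half}
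i(\gamma,\beta)\le(i-2g+4)/2.
\end{equation}

For (1), we delete more efficiently. We may assume there are no loops. If $m>3r-3$, some vertex has valence one or two, and we can lower $r$ by one while deleting at least two edges. Initially $m\le2r+2g-3$. Since $2r+2g-3>3r-3$ for $r<2g$, we can maintain this inequality until $r=3$. Then $m\le2g+3$, so $i(\gamma,\beta)\le g+1$. This is too small for $\gamma$ and $\beta$ to fill.

Part (2) follows from (1) and \eqref{eq:half}. For (3), \eqref{eq:girth} and \eqref{eq:half} show that passing from $\alpha$ to a suitable $\gamma$ multiplies the intersection number by at most $\min\{1/2,\,C\log g/g\}$. This is at most $g^{-c}$ for a universal $c>0$. Now iterate.
\end{proof}

\subsection{Flat structures and rectangles}
From now on, unless stated otherwise, $f$ is pseudo-Anosov. Give $S$ the singular flat metric of area one in which $f$ stretches horizontal leaves by $\lambda$ and contracts vertical leaves by $\lambda$. Every half-leaf is dense or ends at a singularity, and no leaf joins singularities. A leaf preserved by $f$ contains exactly one fixed point. In the universal cover $\wt S$, a horizontal and a vertical leaf meet at most once. Every singularity has at least three horizontal prongs, so the total number $p$ of horizontal prongs satisfies
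\begin{equation}\label{eq:prongs}
p\le12(g-1).
\end{equation}

A \define{segment} is an open arc of a leaf, of finite length $|\cdot|$, containing no singularity. A \define{rectangle} is a locally isometric immersion of an open Euclidean rectangle into the nonsingular part of $S$, with horizontal and vertical sides. Its lifts to $\wt S$ are embedded and convex. Two overlapping lifted rectangles $\wt R,\wt R'$ can be developed together into the plane as $I\times J$ and $I'\times J'$. We say that $\wt R'$ \define{crosses} $\wt R$ if $\overline I\subset I'$ and $\overline{J'}\subset J$. This relation is transitive.

Part (1) of the next lemma is the mechanism of \cite[Lemma 3.1]{AFT}.

\begin{lemma}\label{lem:cross}\leavevmode
\begin{enumerate}
\item If $\wt f$ is a lift of $f$ and $\wt f(\wt R)$ crosses $\wt R$, then $\wt f$ has a fixed point in $\wt R\cap\wt f(\wt R)$.
\item If $R,R'$ are embedded rectangles, then all but at most eight components of $R\cap R'$ come from pairs of lifts of which one crosses the other.
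\end{enumerate}
\end{lemma}

\begin{proof}
For (1), $\wt f^{-1}$ contracts $I'$ onto $I$, and $\wt f$ contracts $J$ onto $J'$. The fixed points of these contractions are the coordinates of the required point. For (2), if neither lift crosses the other, the closure of their intersection contains a corner of one of them. Each of the eight corners accounts for at most one component.
\end{proof}

\section{Return curves}\label{sec:return}

Let $V$ be a vertical segment. Cut the horizontal leaves along $V$, discarding the finitely many that contain a singularity or an endpoint of $V$. The resulting compact arcs are the \define{return arcs} of $V$. They fall into parallel families, which sweep out disjoint embedded rectangles called \define{strips}. The strips cover $S$ apart from their boundaries, and their heights add up to $|V|$. The prongs and the endpoints of $V$ divide the two sides of $V$ into at most $p+6$ intervals, and each strip uses two of them. Hence there are at most $6g$ strips.

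A return arc $\eta$, together with the subarc of $V$ between its endpoints, forms a \define{return curve} $\beta$. It is simple, and it is essential because transverse leaves of $\wt S$ meet at most once. Two return curves of $V$ can be isotoped to meet at most once. Indeed, each meets a thin disk around a long compact subarc of $V$ in a single arc, and they are disjoint outside that disk.

A \define{random} return arc is chosen according to transverse measure, divided by $|V|$. The same definitions apply to a horizontal segment $H$, whose return arcs are vertical.

\begin{lemma}[Averaging]\label{lem:average}
Let $V,V'$ be vertical segments on different leaves, and let $H$ be a horizontal segment. Let $\eta,\eta',\nu$ be independent random return arcs of $V,V',H$, with return curves $\beta,\beta',\alpha$.
\begin{enumerate}
\item The expected length of $\eta$ is $1/|V|$, and $\EE\,\#(\eta\cap V')=|V'|/|V|$.
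\item If $J$ and $J'$ are measurable unions of return arcs of $V$ and $H$ respectively, then
\[
\EE\big[\#(\eta\cap\nu)\cdot\mathbf 1_{\eta\subset J,\ \nu\subset J'}\big]=\frac{\area(J\cap J')}{|V||H|}.
\]
In particular, $\EE\,\#(\eta\cap\nu)=1/(|V||H|)$.
\item Almost surely,
\[
i(\alpha,\beta)\le\#(V\cap H)+\#(\eta\cap\nu),\qquad i(\beta,\beta')\le\#(\eta\cap V')+\#(\eta'\cap V).
\]
\end{enumerate}
The same statements hold with the two foliations exchanged.
\end{lemma}

\begin{proof}
Almost every point of $S$, and almost every point of $V'$, lies on exactly one return arc of $V$. The area element is the product of the two transverse measures. So (1) and (2) follow from Fubini's theorem. For (3), a random return arc almost surely avoids any given parallel leaf, so these are the only intersections.
\end{proof}

\section{The proof of Theorem~\ref{th:count}}\label{sec:count}

For $t\in\RR$, let $\mathcal C_t$ be the set of all return curves of vertical segments of length $e^{-t}$ and of horizontal segments of length $e^t$. Define
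\[
D(s,t)=\sup\{d(\alpha,\beta):\alpha\in\mathcal C_s,\ \beta\in\mathcal C_t\}.
\]
The function $D$ is symmetric and satisfies the triangle inequality.

\begin{lemma}\label{lem:progress}
There is a universal $C_0\ge1$ with the following properties.
\begin{enumerate}
\item $D(s,t)\le C_0(1+|s-t|/\log g)$.
\item If $s\le t$ and $D(s,t)>C_0$, then every vertical segment of length at least $e^{-s}$ meets every horizontal segment of length at least $e^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The return curves of one segment form a set of diameter at most $2$. Lemma~\ref{lem:average} gives two further facts.

First, two parallel segments on different leaves, whose lengths have ratio $e^x$, have return curves that meet at most $e^x+e^{-x}$ times. Segments on the same leaf can be compared through a third segment.

Second, disjoint segments $V,H$ with $|V||H|\ge1$ have return curves that meet at most once. Such pairs exist at every scale: a vertical $V$ of length $e^{-t}$ has a return arc of length at least $e^t$, which contains a horizontal segment of length $e^t$ disjoint from $V$.

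These facts and Lemma~\ref{lem:intersection}(3) prove (1). In particular, each $\mathcal C_t$ has universally bounded diameter. If the conclusion of (2) fails, pass to subsegments of lengths exactly $e^{-s}$ and $e^t$. The second fact then gives a universal bound on $D(s,t)$. Take $C_0$ larger than this bound.
\end{proof}

Write $\tau=\log\lambda$ and $d=d(f)$. Since $f(\mathcal C_0)=\mathcal C_\tau$, we have
\begin{equation}\label{eq:lip}
d\le D(0,\tau)\le C_0(1+\log\lambda/\log g).
\end{equation}
(For stable translation length, a bound of this order is due to Gadre, Hironaka, Kent, and Leininger \cite{GHKL}.) We use it to absorb powers of the genus:
\begin{equation}\label{eq:absorb}
g\le\lambda^{2C_0/d}\qquad\text{whenever }d\ge2C_0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:count}]
Set $C=84C_0$ and $N=6g$, and assume $d\ge C$.

\emph{The upper bound.} Decompose $S$ into at most $N$ strips. For a strip $R$, each component of $R\cap f(R)$ contains at most one fixed point. A component coming from a crossing has area $\area(R)/\lambda$, so there are at most $\lambda+8$ components. The boundaries of the strips lie in at most $2N+1$ leaves, each containing at most one fixed point. Thus
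\[
\#\Fix(f)\le N(\lambda+8)+2N+1\le g^8\lambda,
\]
and \eqref{eq:absorb} gives the upper bound.

\emph{A short interval with much progress.} Let $m=\lfloor d/(30C_0)\rfloor\ge d/(60C_0)$. Divide $[0,\tau]$ into $m$ equal intervals. One of them, say $[s,s']$, has $D(s,s')\ge30C_0$.

Move right from $s$ in steps of length $\log g$, stopping at the first point $u$ with $D(s,u)>C_0$. By Lemma~\ref{lem:progress}(1), $D(s,t)\le3C_0$ for all $t\in[s,u]$. Define $u'$ in the same way, moving left from $s'$. Then $[s,u]$ and $[u',s']$ are disjoint, and $D(u,u')\ge24C_0$. Lemma~\ref{lem:progress}(1) now gives
\begin{equation}\label{eq:room}
u'-u\ge23\log g,\qquad D(u+9\log g,\ u'-9\log g)>C_0.
\end{equation}

\emph{Two rectangles.} Fix a horizontal segment of length $e^{s'}$, and let $R_2$ be its largest strip, of width $w_2$ and height $h_2$. Then $\area(R_2)\ge1/N$ and $w_2\le e^{s'}$. Since $D(u',s')>C_0$, Lemma~\ref{lem:progress}(2) bounds the length of every return arc. So
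\[
h_2\le e^{-u'},\qquad w_2\ge e^{u'}/N.
\]
Put $R=f^{-1}(R_2)$. Fix a vertical segment of length $e^{-s}$, and choose one of its strips $R_1$ with $\area(R\cap R_1)\ge1/N^2$. Its height satisfies $h_1\le e^{-s}$. Since $D(s,u)>C_0$, we get in the same way
\[
w_1\le e^u,\qquad h_1\ge e^{-u}/N^2.
\]

As $2N^2\le g^9$, it follows from \eqref{eq:room} and Lemma~\ref{lem:progress}(2) that the middle half of the vertical midline of $R_1$ meets the middle half of the horizontal midline of $R_2$. Also by \eqref{eq:room}, $h_2<h_1/2$ and $w_1<w_2/2$. Hence there are lifts such that $\wt R_2$ crosses $\wt R_1$.

\emph{Counting.} Every component of $R\cap R_1$ has width at most $e^{s'}/\lambda$ and height at most $e^{-s}$, hence area at most $\lambda^{1/m-1}$. So the number of components is at least $X=\lambda^{1-1/m}/N^2$. By \eqref{eq:absorb},
\[
X/9\ \ge\ \lambda^{1-1/m}g^{-12}\ \ge\ \lambda^{1-C/d}\ \ge\ 1.
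\]
In particular, the height of $R$, which is at least $\lambda e^{-s'}/N=NXe^{-s}$, exceeds $h_1$. So no lift of $R$ crosses $\wt R_1$. By Lemma~\ref{lem:cross}(2), at least $X-8$ components come from lifts $\wt R$ that are crossed by $\wt R_1$.

For each such $\wt R$, choose the lift $\wt f$ that takes $\wt R$ to $\wt R_2$. By transitivity, $\wt R_2$ crosses $\wt R$. Hence $\wt f$ has a fixed point in $\wt R\cap\wt R_2\subset\wt R\cap\wt R_1$. Distinct components give distinct fixed points of $f$, so
\[
\#\Fix(f)\ge X-8\ge X/9\ge\lambda^{1-C/d}.\qedhere
\]
\end{proof}

\section{Large rectangles}\label{sec:large}

Some strip has area at least $1/(6g)$. This is not enough for Theorem~\ref{th:threshold}, where we will need to beat $1/(4g)$. The following is a relative of the problem of finding a large empty box among points in a square; compare \cite{BC}.

\begin{lemma}\label{lem:large}
The surface $S$ contains a rectangle of area $\dfrac{4}{15(g-1)}$.
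\end{lemma}

\begin{proof}
Let $a$ be the supremum of the areas of rectangles. We may assume it is finite. Divide all vertical lengths by $a$, so that every rectangle has area at most $1$ and $S$ has area $1/a$.

Slit $S$ along each of the $p$ horizontal prongs, to a length between $0.5$ and $0.501$. Choose the lengths so that the tips lie on distinct nonsingular vertical leaves. Through each tip, draw the vertical segment that extends in both directions until it reaches a slit, and call it a \emph{switch}. The slits and switches cut $S$ into rectangles, which we call \emph{bands}. One side of a switch is the end of a single band, its \emph{trunk}. The other side is divided by the slit into the ends of two bands, its \emph{branches}. The widths of all the bands add up to the total length of the slits, which is at most $0.501p$.

A horizontal leaf leaving a band can reach a singularity only by running the length of a slit. So every band extends by $1/2$ at both ends to a rectangle. The same is true of a branch after it has been continued through its trunk.

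Consider a switch whose branches have heights $x\ge y$ and widths $\ell_1,\ell_2$, and whose trunk has height $x+y$ and width $L$. Put $u=1+L$ and $v=1+L+\ell_1$. The extended rectangles show that $x+y\le1/u$ and $x\le1/v$. In particular, $y\le1/2$. Therefore
\begin{align*}
L(x+y-\tfrac12)+\ell_1(x-\tfrac12)+\ell_2(y-\tfrac12)
&\le(u-1)\Big(\frac1u-\frac12\Big)+(v-u)\Big(\frac1v-\frac12\Big)\\
&=\frac52-\Big(\frac1u+\frac uv+\frac v2\Big)\\
&\le\frac52-3\cdot2^{-1/3}<0.119,
\end{align*}
by the inequality of arithmetic and geometric means.

Summing over the $p$ switches counts every band twice. Writing $\ell$ and $h$ for the width and height of a band, we obtain
\[
\frac1a=\sum\ell h=\frac12\sum\ell+\sum\ell\,(h-\tfrac12)\le0.2505\,p+0.0595\,p\le3.72\,(g-1).
\]
Since $3.72<15/4$, the lemma follows.
\end{proof}

\section{The proof of Theorem~\ref{th:threshold}}\label{sec:threshold}

Fix a rectangle $R$ as in Lemma~\ref{lem:large}, of width $w$ and height $h$. Its \define{axes} are the vertical and horizontal segments $V_0,H_0$, centered at the center of $R$, of lengths $(1-1/\lambda)h$ and $(1-1/\lambda)w$.

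\begin{lemma}\label{lem:axes}
If $f$ has no fixed points, then $V_0\cup H_0$ is disjoint from its image. If in addition $d(f)\ge2$, then $V_0\cap H_0$ is a single point.
\end{lemma}

\begin{proof}
No leaf is preserved by $f$, so each axis misses its own image. Suppose that $f(H_0)$ meets $V_0$, or that $f(V_0)$ meets $H_0$. Lift the intersection, and develop $\wt R$ with its center at the origin. In both cases the center $(b,c)$ of $\wt f(\wt R)$ satisfies $|b|<(\lambda-1)w/2$ and $|c|<(1-1/\lambda)h/2$. So $\wt f(\wt R)$ crosses $\wt R$, contradicting Lemma~\ref{lem:cross}(1).

If the axes meet twice, their union contains a return curve. That curve is disjoint from its image.
\end{proof}

Suppose now that $f$ has no fixed points and $d(f)\ge2$. Let $V\subset V_0$ and $H\subset H_0$ be segments, and put $\mu=1/(|V||H|)$. Let $\eta,\nu$ be independent random return arcs of $V,H$, with curves $\beta,\alpha$. Note that $f(\nu)$ is a random return arc of $f(H)$. Lemmas~\ref{lem:average} and~\ref{lem:axes} give
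\begin{equation}\label{eq:key}
i(\alpha,\beta)\le1+\#(\eta\cap\nu)\quad\text{almost surely},\qquad
\mathbb P\big(i(\beta,f(\alpha))\ne0\big)\le\mu/\lambda.
\end{equation}

\subsection{A bound in every genus}

\begin{proposition}\label{prop:four}
If $f$ has no fixed points, then $d(f)\le4$.
\end{proposition}

\begin{proof}
Assume $d(f)\ge2$, take $V=V_0$ and $H=H_0$, and put $t=\lambda+1/\lambda$. As no leaf is preserved,
\[
i(\alpha,f(\alpha))\le\#(\nu\cap f(H))+\#(f(\nu)\cap H).
\]
The right side has expectation $t$. If $t<14g-12$, we are done by Lemma~\ref{lem:intersection}(2).

So suppose $t\ge14g-12$. Then $\lambda>14g-13$ and
\[
(1-1/\lambda)^2=\frac{t-2}{\lambda}>\frac{14g-14}{14g-12},\qquad\text{hence}\qquad\mu<\frac{15}{56}(14g-12).
\]
By Markov's inequality, $\#(\eta\cap\nu)\ge6g-5$ with probability at most $\mu/(6g-5)<5/8$. Also $\mu/\lambda<2/7$. Since $5/8+2/7<1$, \eqref{eq:key} provides curves with $i(\alpha,\beta)\le6g-5$ and $i(\beta,f(\alpha))=0$. Apply Lemma~\ref{lem:intersection}(1).
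\end{proof}

\subsection{Large stretch factors}
To lower the bound to $3$, we want $\alpha$ and $\beta$ not to fill. The average $\mu\approx\frac{15}{4}g$ is too large by a factor just under two. We recover that factor by using the absence of fixed points a second time.

\begin{proposition}\label{prop:large}
If $f$ has no fixed points and $\lambda\ge10^8g^2$, then $d(f)\le3$.
\end{proposition}

\begin{proof}
Assume $d(f)\ge2$. Let $V,H$ be the segments concentric with the axes, of lengths $0.99h$ and $0.99w$. Then $\mu<3.83(g-1)$. Call a return arc \emph{short} if its length is at most $100$ times the average. A random return arc is short with probability at least $0.99$. Let $J$ and $J'$ be the unions of the short return arcs of $V$ and of $H$.

We claim that
\begin{equation}\label{eq:overlap}
\area(J\cap f(J'))\le0.01.
\end{equation}
Put $L=100/|V|$ and $\delta=100/(\lambda|H|)$. A point $z\in J\cap f(J')$ is joined to $V$ by a horizontal arc of length at most $L$, and to $f(H)$ by a vertical arc of length at most $\delta$. Slit all horizontal prongs to length $L$.

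Suppose that $z$ is at vertical distance more than $\delta$ from the slits. Then the two arcs are adjacent sides of a rectangle whose closure contains no singularity. The corner opposite $z$ lies within $\delta$ of $V$ along its vertical leaf, and within $L$ of $f(H)$ along its horizontal leaf. Now
\[
\delta=\frac{100\mu}{\lambda}\,|V|<0.001\,h,\qquad L=\frac{100\mu}{\lambda}\,\lambda|H|<0.001\,\lambda w.
\]
So that corner lies in $V_0\cap f(H_0)$, contrary to Lemma~\ref{lem:axes}.

Thus $J\cap f(J')$ lies within vertical distance $\delta$ of the slits. By \eqref{eq:prongs}, its area is at most $2pL\delta\le24\cdot10^4(g-1)\mu/\lambda<0.01$. This proves \eqref{eq:overlap}.

Since $f$ preserves area, $\area(J)+\area(J')\le1.01$, and so $\area(J\cap J')\le0.505$. By \eqref{eq:key}, with probability at least $0.97$ both arcs are short and $i(\beta,f(\alpha))=0$. By Lemma~\ref{lem:average}(2), the expectation of $\#(\eta\cap\nu)$, conditioned on this event, is at most
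\[
\frac{0.505\,\mu}{0.97}<2g-2.
\]
Hence there are curves with $i(\alpha,\beta)\le2g-2$ and $i(\beta,f(\alpha))=0$. The first pair does not fill, so $d(\alpha,f(\alpha))\le3$.
\end{proof}

\subsection{Small stretch factors}
Here fixed points play no role. We again use random curves, now taken from level sets. The first lemma adapts the graph-theoretic construction of short loops used in \cite{BPS}. The estimate that follows it is an averaged form of the inequality between intersection number and extremal length \cite{Minsky}.

\begin{lemma}\label{lem:functions}
For all sufficiently large $g$, there is an integer $n\ge g/(C\log g)$ with the following property. Every closed hyperbolic surface $X$ of genus $g$ carries smooth functions $u_1,\dots,u_n\colon X\to[0,1]$ with disjoint supports, such that $\int|\nabla u_j|^2\le C\log g$ and every regular level set $u_j^{-1}(r)$, $0<r<1$, has an essential component.
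\end{lemma}

\begin{proof}
Let $X_0$ be the set of points of injectivity radius at least $1/2$. Its complement is a union of disjoint annuli, so the image of $H_1(X_0;\RR)$ in $H_1(X;\RR)$ has dimension at least $g$. Choose a maximal $\frac1{10}$-separated subset of $X_0$, and join two of its points by a geodesic when their distance is less than $\frac3{10}$. The resulting graph has $O(g)$ edges, and only $O(1)$ of them meet any ball of radius $1$. Every loop in $X_0$ is homotopic to an edge loop. So there is a subgraph $G$ of Betti number $g$ whose first homology injects into $H_1(X;\RR)$.

Choose embedded cycles in $G$ one at a time. After each choice, delete all edges that come within distance $\frac15$ of the chosen cycle. While fewer than $g/2$ edges have been deleted, \eqref{eq:girth} supplies a cycle of length $O(\log g)$, and choosing it deletes $O(\log g)$ further edges. We obtain $n\ge g/(C\log g)$ homologically nontrivial loops of length $O(\log g)$, at pairwise distance more than $\frac15$.

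Let $u_j$ equal $1$ on the $j$th loop, with support in its $\frac1{10}$-neighborhood and with universally bounded gradient. Its energy is $O(\log g)$. A regular level set separates the $j$th loop from the others. Since none of the loops is contractible, the components of the level set cannot all bound disks.
\end{proof}

\begin{proposition}\label{prop:small}
There is a universal $C$ such that, if $m\in\{2,3\}$ and $C\lambda^{1/m}\log^2g<g$, then $d(f)\le m$.
\end{proposition}

\begin{proof}
By enlarging $C$, we may assume $g$ is large. Let $X_0,\dots,X_m$ be equally spaced conformal structures along the Teichm\"uller axis of $f$, such that $f\colon X_0\to X_m$ is conformal. The identity map $X_k\to X_{k+1}$ is $\lambda^{2/m}$-quasiconformal, and is smooth away from the singularities.

For $k<m$, apply Lemma~\ref{lem:functions} to $X_k$. Choose one of the $n$ functions and a level in $(0,1)$ uniformly at random, and let $\alpha_k$ be an essential component of that level set. Make these choices independently, and put $\alpha_m=f(\alpha_0)$. Then $\alpha_m$ arises in the same way from functions on $X_m$, and consecutive curves are independent.

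Let $u$ and $v$ be the sums of the $n$ functions on $X_k$ and on $X_{k+1}$. Measured on $X_k$, the energy of $u$ is at most $Cn\log g$, and that of $v$ is at most $\lambda^{2/m}Cn\log g$. The area formula and the Cauchy--Schwarz inequality give
\[
\EE\,i(\alpha_k,\alpha_{k+1})\le\frac1{n^2}\int|du\wedge dv|\le\frac{C\lambda^{1/m}\log g}{n}\le\frac{C\lambda^{1/m}\log^2g}{g}.
\]
If the right side is less than $1/3$, then with positive probability all consecutive curves are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:threshold}]
Let $f$ be any homeomorphism without fixed points, with $d(f)\ge3$. Its mapping class is pseudo-Anosov, by an observation of Futer and of Wright \cite[Section 1]{AFT}. The pseudo-Anosov representative also has no fixed points \cite{Thurston,BK}, so we replace $f$ by it. Proposition~\ref{prop:four} gives $d(f)\le4$.

Suppose $d(f)=4$. Then $\lambda<10^8g^2$ by Proposition~\ref{prop:large}, and $g\le C\lambda^{1/3}\log^2g$ by Proposition~\ref{prop:small}. Together these bound both $g$ and $\lambda$ by universal constants. Each genus has only finitely many conjugacy classes of pseudo-Anosov maps with bounded stretch factor \cite[Chapter 14]{FM}.
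\end{proof}

\section{Examples}\label{sec:examples}

The construction imitates the Lang covering behind the curves of Deligne and Lusztig \cite{DL}, which can fail to acquire new points over a quadratic extension. A related arithmetic coincidence underlies the short periods of quantum cat maps \cite{FND}.

\begin{construction}\label{con:lang}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda_0^{\pm1}$, where $\lambda_0>1$. Call its expanding and contracting directions horizontal and vertical. The map $A$ acts on the sphere $P=(\RR^2/\ZZ^2)/\pm1$, and it exchanges the two points represented by $(\frac13,0)$ and $(\frac23,\frac13)$. Let $\Sigma\to P$ be the double cover branched at these two points, with deck involution $z$. Choose a lift $A_\Sigma$ of $A$. It commutes with $z$.

For odd $n$, let $\Lambda=(A^n-1)\ZZ^2$, a sublattice of index $N=\lambda_0^n+\lambda_0^{-n}-2$. Define
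\[
\wh S=\RR^2\times_P\Sigma,\qquad S=\wh S/\Lambda,\qquad\varphi=(A,A_\Sigma),\qquad f=z\varphi^{2n}.
\]
The surface $\wh S$ does not depend on $n$. It is a double cover of the plane, branched over an $A$-invariant, $\ZZ^2$-periodic set $B\subset\frac13\ZZ^2$. The surface $S$ is a double cover of $\RR^2/\Lambda$ with $4N$ branch points, so it has genus $g=2N+1$. The map $f$ is pseudo-Anosov, with $\lambda=\lambda_0^{2n}\sim g^2/4$. We use the flat metric pulled back from the plane, without normalizing its area.
\end{construction}

\begin{lemma}\label{lem:free}
If $A^{2n}$ fixes $x\in\RR^2/\Lambda$, then $x$ has two preimages in $S$, and $f$ exchanges them. In particular, $f$ has no fixed points.
\end{lemma}

\begin{proof}
Lift $x$ to the plane. Then $(A^n-1)(A^n+1)x\in(A^n-1)\ZZ^2$, so $(A^n+1)x\in\ZZ^2$. Thus the image of $x$ in $P$ is already fixed by $A^n$. It is not a branch point, because $n$ is odd. The map $A_\Sigma^n$ permutes the two points of $\Sigma$ above it, so $A_\Sigma^{2n}$ fixes both, and $f$ acts on them as $z$.
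\end{proof}

Lemma~\ref{lem:free} also tells us on which sheet a curve meets its image. Let $\wh\xi,\wh\eta\in\wh S$ lie over $\xi,\eta\in\RR^2$. Call a path from $\xi$ to $\eta$ in $\RR^2\smallsetminus B$ \define{odd} if its lift starting at $\wh\xi$ ends at $z\wh\eta$. The \define{elbow} from $\xi$ to $\eta$ is the path that runs first vertically and then horizontally.

\begin{lemma}\label{lem:elbow}
There are $\delta,M>0$, independent of $n$, with the following property. Let $\alpha$ be a closed geodesic in $S$ made of saddle connections. After applying a power of $\varphi$, a lift of $\alpha$ to $\wh S$ contains straight arcs $u,v$, interior to saddle connections, such that:
\begin{enumerate}
\item $u$ has horizontal extent $\delta$ and absolute slope at most $M$, while $v$ has vertical extent $\delta$ and absolute slope at least $1/M$;
\item for all $\wh\xi\in u$ and $\wh\eta\in v$, the elbow from $\xi$ to $\eta$ has length at most $M$, stays at least $\delta$ from $B$, and is odd.
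\end{enumerate}
\end{lemma}

\begin{proof}
Take consecutive saddle connections $\sigma_1,\sigma_2$ of the lift, meeting over $b\in B$. They make an angle of at least $\pi$ on both sides. Applying a power of $\varphi$, we arrange that the product of their absolute slopes lies in $[\lambda_0^{-2},\lambda_0^2]$. Label them so that $\sigma_1$ has the smaller absolute slope.

Suppose no constants $\delta,M$ work. Take a sequence of counterexamples with $\delta\to0$ and $M\to\infty$. After translating by $\ZZ^2$ and passing to a subsequence, $b$ is constant and the directions of $\sigma_1,\sigma_2$ converge to two rays in $\wh S$. An odd elbow that avoids $B$ remains so under small perturbations. It is therefore enough to find one between suitable points of the limiting rays.

First suppose the rays are neither horizontal nor vertical. Saddle connections have length at least $1/3$, so we may use points very close to $b$, in either order. If the rays project into equal or adjacent quadrants at $b$, the elbow turns through less than $\pi$ about $b$. Its lift cannot reach the other ray, so it is odd. If they project into opposite quadrants, the elbows from $\xi$ to $\eta$ and from $\eta$ to $\xi$ together bound a small rectangle around $b$. So exactly one of them is odd.

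Otherwise, the first ray is horizontal and the second is vertical. The product of the horizontal and vertical extents of a nonzero vector of $\frac13\ZZ^2$ is bounded below, since it is proportional to the integral form $|x^2-xy-y^2|$. Hence the lengths of $\sigma_1,\sigma_2$ tend to infinity, and we may use any $\xi$ on the first ray and $\eta$ on the second. Choose $b'\in B$ in the open quadrant bounded by the projected rays. Fix a generic $\eta$ beyond the height of $b'$, and move $\xi$ across the vertical line through $b'$. The elbow sweeps over $b'$ and over no other point of $B$, so its parity changes. One of the two elbows is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:examples}]
Use Construction~\ref{con:lang} with $n$ large. By Lemma~\ref{lem:free}, only the bound on intersection numbers remains. Represent a curve $\alpha$ by a geodesic made of saddle connections. Since $\varphi$ commutes with $f$, we may assume that $\alpha$ contains arcs $u,v$ as in Lemma~\ref{lem:elbow}.

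Suppose that $\wh\xi\in u$ and $\wh\eta\in v$ satisfy $A^{2n}\xi-\eta=k\in\Lambda$. We claim that $f$ takes the image of $\wh\xi$ in $S$ to the image of $\wh\eta$. Let $\zeta$ be the fixed point of $F(x)=A^{2n}x-k$, and let $\wh F$ be the lift of $f$ to $\wh S$ that covers $F$. Solving for $\zeta$ shows that it lies within $O(M/\lambda)$ of the corner of the elbow from $\xi$ to $\eta$. So the path $[\xi,\zeta]\cup[\zeta,\eta]$ is odd when $n$ is large.

Lift $[\xi,\zeta]$ from $\wh\xi$, and call its endpoint $\wh\zeta$. By Lemma~\ref{lem:free}, $\wh F$ takes this lift to a lift of $[\eta,\zeta]$ that runs from $\wh F(\wh\xi)$ to $z\wh\zeta$. So the lift of $[\zeta,\eta]$ starting at $\wh\zeta$ ends at $z\wh F(\wh\xi)$. Oddness says that it ends at $z\wh\eta$. This proves the claim.

Each such pair $(\xi,\eta)$ gives a crossing of $f(\alpha)$ with $\alpha$ at a nonsingular point. It is transverse, because $A^{2n}u$ has absolute slope at most $M/\lambda^2$. Transverse crossings of flat geodesics cannot be removed by homotopy, so $i(\alpha,f(\alpha))$ is at least the number of pairs.

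To count them, project $u,v$ to the plane and apply $(A^n-1)^{-1}$, which takes $\Lambda$ to $\ZZ^2$. The arc $A^{2n}u$ becomes an arc $u'$ with horizontal extent at least $\delta\lambda_0^n$ and vertical extent tending to $0$. The arc $v$ becomes an arc $v'$ with vertical extent at least $\delta$ and horizontal extent tending to $0$. The horizontal foliation of $\RR^2/\ZZ^2$ is minimal. So there is an $L$, depending only on $\delta$, such that for large $n$ every subarc of $u'$ with horizontal extent $L$ meets $v'$ modulo $\ZZ^2$. Therefore
\[
i(\alpha,f(\alpha))\ge\lfloor\delta\lambda_0^n/L\rfloor\ge\varepsilon g
\]
for some $\varepsilon>0$ independent of $n$ and $\alpha$.
\end{proof}

\end{document}
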